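\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Bis}{Bis}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Curvature Asymptotics and Strict Pseudoconvexity]
{Curvature Asymptotics and Strict Pseudoconvexity\\
for the Complex Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the converse of the theorem of Cheng and Yau on the boundary behavior
of the complete K\"ahler-Einstein metric. If the curvature of this metric is
close to that of the ball near a $C^{2,\alpha}$ boundary point of a bounded
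pseudoconvex domain, then the point is strictly pseudoconvex. Neither convexity
nor finite type is assumed. The result holds for a general class of K\"ahler
metrics and answers a question of Forn\ae ss on the squeezing function. We also
prove that pinched negative bisectional curvature near a smooth boundary point
forces the point to be of finite type.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-Intro}

Let $\Omega\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain. By Cheng
and Yau \cite{CY} and Mok and Yau \cite{MY}, the problem
\begin{align}\label{eq-KE}\begin{split}
\det(w_{i\bar j})&=e^{(n+1)w},\quad (w_{i\bar j})>0\quad\text{in }\Omega,\\
w&=\infty\quad\text{on }\partial\Omega
\end{split}\end{align}
has exactly one solution for which the K\"ahler metric $g_{i\bar j}=w_{i\bar j}$
is complete. We call $g$ the Cheng-Yau metric. On the unit ball,
$w=-\log(1-|z|^2)$, and the holomorphic sectional curvature $H_g$ equals $-2$.

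For a smooth strictly pseudoconvex domain $\{\rho<0\}$, the boundary behavior of
$w$ is known in great detail. Fefferman \cite{Fe} constructed approximate
solutions, and Cheng and Yau \cite{CY} proved that $w+\log(-\rho)$ has a finite
order of regularity up to the boundary. Lee and Melrose \cite{LM} obtained a
full expansion in powers of $\rho$ and $\rho^{n+1}\log(-\rho)$. Han and Jiang
\cite{HJ} proved that this expansion converges if the boundary is analytic. The
geometric content of the leading term is that
\begin{equation}\label{eq-ACH}
H_g(z,v)\to-2\quad\text{as }z\to p,\text{ uniformly in }v\neq0,
\end{equation}
for each $p\in\partial\Omega$. The localization of \eqref{eq-ACH} to a smooth
strictly pseudoconvex point of a pseudoconvex domain is due to Bland \cite{Bl}
and Gontard \cite{Go}.

Strict pseudoconvexity is a hypothesis in all of these works. We show that it is
also a consequence of \eqref{eq-ACH}.

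\begin{theorem}\label{thm-CY}
There is a constant $\epsilon_n>0$ with the following property. Let $g$ be the
Cheng-Yau metric of a bounded pseudoconvex domain $\Omega\subset\C^n$, and let
$\partial\Omega$ be smooth near $p\in\partial\Omega$. Then the following are
equivalent:
\begin{enumerate}
\item[(i)] $\partial\Omega$ is strictly pseudoconvex at $p$;
\item[(ii)] \eqref{eq-ACH} holds;
\item[(iii)] $|H_g+2|\le\epsilon_n$ in $\Omega\cap U$, for some neighborhood $U$
of $p$.
\end{enumerate}
If all of $\partial\Omega$ is smooth, then the norm of the curvature tensor of
$g$ extends continuously to $\bar\Omega$ if and only if $\Omega$ is strictly
pseudoconvex.
\end{theorem}

The new implication is (iii)$\Rightarrow$(i), and it holds for a much larger
class of metrics. A K\"ahler metric $g$ on $\Omega\cap U$, where $U$ is a
neighborhood of $p$, is called \emph{admissible} if
\begin{enumerate}
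\item[(A1)] $g$ dominates a positive multiple of the Euclidean metric, and
\item[(A2)] every curve in $\Omega\cap U$ converging to a point of
$\partial\Omega\cap U$ has infinite length.
\end{enumerate}
By Yau's Schwarz lemma \cite{Yau}, every complete K\"ahler metric on $\Omega$
with Ricci curvature bounded below is admissible. The following is our main
result.

\begin{theorem}\label{thm-Main}
For $n\ge2$ and $\alpha\in(0,1]$, there is a constant
$\epsilon=\epsilon(n,\alpha)>0$ with the following property. Let
$\Omega\subset\C^n$ be a bounded pseudoconvex domain whose boundary is
$C^{2,\alpha}$ near $p\in\partial\Omega$. If $\Omega\cap U$ carries an
admissible K\"ahler metric $g$ with $|H_g+2|\le\epsilon$, for some neighborhood
$U$ of $p$, then $\partial\Omega$ is strictly pseudoconvex at $p$.
\end{theorem}

A step in the proof is the next result, in which the pinching is arbitrary. We
write $\Bis_g$ for the holomorphic bisectional curvature and $d$ for the
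Euclidean distance to $\partial\Omega$.

\begin{theorem}\label{thm-Type}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain whose boundary is $C^2$
near $p\in\partial\Omega$. Assume that $\Omega\cap U$ carries an admissible
K\"ahler metric $g$ with $-b\le\Bis_g\le-a<0$, for some neighborhood $U$ of $p$.
Then there are constants $\delta=\delta(n,b/a)>0$ and $c>0$ such that
\begin{equation}\label{eq-growth}
|v|_{g(z)}\ge c\,d(z)^{-\delta}|v|
\end{equation}
for all $v\in\C^n$ and all $z\in\Omega$ near $p$. If $\partial\Omega$ is smooth
near $p$, then its D'Angelo type at $p$ is at most $1/\delta$.
\end{theorem}

The closest earlier results concern convex domains. Zimmer \cite{Z1}, \cite{Z2}
characterized strict pseudoconvexity among convex domains by the squeezing
function and by the curvature of a class of K\"ahler metrics. Bracci, Gaussier
and Zimmer \cite{BGZ} proved Theorem \ref{thm-Main} and the finite type
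assertion in Theorem \ref{thm-Type} for convex domains and complete metrics
pinched outside a compact set. Theorems \ref{thm-Main} and \ref{thm-Type} remove
the convexity and are local at one point. Theorem \ref{thm-Type} also extends
the theorem of Yang \cite{Ya} that the bidisc has no complete K\"ahler metric
with pinched negative bisectional curvature. For metrics on products without a
lower curvature bound, see \cite{BG}.

Theorem \ref{thm-Main} has a consequence which does not mention curvature. The
squeezing function $s_\Omega(z)$ is the supremum of those $\sigma$ for which
there is an injective holomorphic map $f$ of $\Omega$ into the unit ball with
$f(z)=0$ and $f(\Omega)\supset\{|x|<\sigma\}$. It tends to $1$ at the boundary
of a $C^2$ strictly pseudoconvex domain, by \cite{DGZ} and \cite{DFW}.
Forn\ae ss asked whether the converse holds for smoothly bounded pseudoconvex
domains; see \cite{FW} and \cite{JK}. Positive answers were given for convex
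domains \cite{Z1}, \cite{Z2}, for points of finite type in $\C^2$ \cite{JK}, and
for $h$-extendible points \cite{Ni}. We obtain the general case.

\begin{corollary}\label{cor-Squeeze}
There is a constant $\sigma=\sigma(n,\alpha)<1$ with the following property. If
$\Omega\subset\C^n$ is a bounded pseudoconvex domain, $\partial\Omega$ is
$C^{2,\alpha}$ near $p$, and $\liminf_{z\to p}s_\Omega(z)>\sigma$, then
$\partial\Omega$ is strictly pseudoconvex at $p$.
\end{corollary}

In particular, a bounded $C^{2,\alpha}$ domain biholomorphic to a bounded $C^2$
strictly pseudoconvex domain is itself strictly pseudoconvex. The condition
$\alpha>0$ cannot be dropped in Theorem \ref{thm-Main} or Corollary
\ref{cor-Squeeze}: Forn\ae ss and Wold \cite{FW} constructed a $C^2$ convex
domain which is not strictly pseudoconvex and whose squeezing function tends to
$1$. Our constants $\epsilon$ and $\sigma$ come from a compactness argument and
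are not explicit.

We now describe the difficulty and the method. In the earlier works, the domain
is rescaled near $p$ and compared with a limit domain. Convexity or
$h$-extendibility is what makes the limit exist. No such rescaling is available
for a general pseudoconvex domain, even of finite type.

Instead of the domain, we rescale only the constant vector field given by the
inner normal $\nu$ at $p$. We pull it back to the ball by almost isometric
holomorphic charts. The bounded plurisubharmonic function of Diederich and
Forn\ae ss \cite{DF} yields a one-sided Harnack inequality for $d$, and this is
enough to extract a nonzero limit $\xi$. Translations of $\Omega$ then show that
the flow of $\xi$ exists for all complex times in a half-plane. The idea of
obtaining a group in the limit from translations goes back to Frankel \cite{Fr}
in the convex case. We prove that any such flow contracts volume at least like
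$s^{-n-1}$ in time $s$. Iterating over scales gives
$\det g(p+t\nu)\ge ct^{-\beta}$ with $\beta$ close to $n+1$, which is impossible
if the Levi form degenerates. This last comparison of exponents is in the spirit
of \cite{Z2}.

The argument needs metric balls of fixed radius to shrink to $p$ as their
centers approach $p$. We prove this together with Theorem \ref{thm-Type}, by
applying the subharmonicity argument of Yang \cite{Ya} on the complex normal
line at every scale.

Section \ref{sec-Prelim} contains notation and two lemmas on pseudoconvex
boundaries. Section \ref{sec-Charts} introduces the charts, and Section
\ref{sec-Normal} estimates the metric along the normal. Theorem \ref{thm-Type}
is proved in Section \ref{sec-Type}. Section \ref{sec-Ball} treats vector fields
on the ball, and Theorem \ref{thm-Main} is proved in Section \ref{sec-Main}.
Theorem \ref{thm-CY} and Corollary \ref{cor-Squeeze} are deduced in Section
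\ref{sec-Appl}. The appendix gives the construction of the charts.

\section{Preliminary}\label{sec-Prelim}

We write $\B_r=\{x\in\C^n:|x|<r\}$, $\B=\B_1$, and $\D$ for the unit disc. For a
K\"ahler metric $g$, we set $|v|_g^2=g_{i\bar j}v^i\bar v^j$. The length of a
curve is $\int|\gamma'|_g$, and $B_g(z,R)$ is the open metric ball. The
curvature tensor is
$$R_{i\bar jk\bar l}=-\partial_k\partial_{\bar l}g_{i\bar j}
+g^{\bar qm}\partial_kg_{i\bar q}\partial_{\bar l}g_{m\bar j},$$
and
$$\Bis_g(u,v)=\frac{R(u,\bar u,v,\bar v)}{|u|_g^2|v|_g^2},\qquad
H_g(v)=\Bis_g(v,v).$$
By polarization, $H_g$ determines $R$ linearly. The metric
$g_0=-(\log(1-|x|^2))_{i\bar j}$ on $\B$ has $H=-2$, $-2\le\Bis\le-1$, and
$\det g_0=(1-|x|^2)^{-n-1}$.

We use three standard facts. First, if $v(\zeta)\ne0$ is a holomorphic vector
field along a holomorphic curve $f(\zeta)$, and $\Bis_g\le-1$, then
\begin{equation}\label{eq-subh}
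\partial_\zeta\partial_{\bar\zeta}\log|v|_g^2\ge|f'|_g^2.
\end{equation}
Second, if $f$ is holomorphic on $\D$ and $H_g\le-1$ on $f(\D)$, then the
Ahlfors-Schwarz lemma gives
\begin{equation}\label{eq-Ahlfors}
|f'(0)|_g\le\sqrt2.
\end{equation}
No completeness is needed here. Third, if $u>0$ is superharmonic in $\B_r$ and
$0<s<s'<r$, then
\begin{equation}\label{eq-Harnack}
\inf_{\B_{s'}}u\ge c(n,s/r,s'/r)\inf_{\B_s}u,
\end{equation}
with $c>0$. This follows by comparison with a multiple of
$|x|^{2-2n}-r^{2-2n}$.

From now on, $\Omega$ is bounded and pseudoconvex, and $\partial\Omega$ is $C^2$
near $p$. We take $d$ to be negative outside $\bar\Omega$, so that $d$ is $C^2$
near $p$. Let $\nu_q\in\C^n$ be the inner unit normal at $q\in\partial\Omega$,
and write $\partial d_z(v)=\sum d_{z^i}(z)v^i$. The derivative of $d$ in the
direction $v$ is $2\re\partial d_z(v)$, and $2\partial d_q(\nu_q)=1$.

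Admissibility is preserved when $U$ is shrunk. We take $U$ to be a Euclidean
ball centered at $p$, so small that
\begin{equation}\label{eq-U}
|2\partial d_z(\nu_q)-1|\le\tfrac12\quad\text{for }z\in U,\
q\in\partial\Omega\cap U,
\end{equation}
and that Lemma \ref{lem-DF} below holds. Let $U'$ be the concentric ball of half
the radius. If $H_g\le-1$ in $\Omega\cap U$, then \eqref{eq-Ahlfors}, applied to
affine discs, gives
\begin{equation}\label{eq-upper}
|v|_{g(z)}\le\frac{\sqrt2\,|v|}{d(z)}\quad\text{for }z\in\Omega\cap U'.
\end{equation}

The first lemma is a local form of the theorem of Diederich and Forn\ae ss
\cite{DF}. We include the proof because we need an exponent independent of
$\Omega$.

\begin{lemma}\label{lem-DF}
If $U$ is small, there is a continuous function $\psi$ on $\bar\Omega\cap U$,
plurisubharmonic in $\Omega\cap U$, such that
$\frac12d^{1/2}\le-\psi\le d^{1/2}$.
\end{lemma}

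\begin{proof}
Set $\psi=-e^{-\varphi}$, where $\varphi=-\frac12\log d+K|z-p|^2$. We need
$\varphi_{i\bar j}v^i\bar v^j\ge|\partial\varphi(v)|^2$. By Oka's lemma,
$-\log d$ is plurisubharmonic in $\Omega$. Hence $-d_{i\bar j}v^i\bar v^j\ge0$
if $\partial d(v)=0$. Since the second derivatives of $d$ are bounded near $p$,
it follows that
$$-d_{i\bar j}v^i\bar v^j\ge-2C|v||\partial d(v)|\quad\text{for all }v.$$
Put $X=|\partial d(v)|/d$. If $K|z-p|\le1$, then
$|\partial\varphi(v)|\le\frac12X+|v|$, and
$$\varphi_{i\bar j}v^i\bar v^j-|\partial\varphi(v)|^2
\ge\tfrac14X^2-(C+1)X|v|+(K-1)|v|^2.$$
This is nonnegative for $K=1+(C+1)^2$. Moreover, $K|z-p|^2\le1/K\le\frac12$,
which gives the bounds on $\psi$.
\end{proof}

The second lemma goes back to Bedford and Forn\ae ss \cite{BF}.

\begin{lemma}\label{lem-phase}
Let $q\in\partial\Omega\cap U$, and set
$\theta(z)=\arg\partial d_z(\nu_q)\in[-\frac\pi6,\frac\pi6]$ for $z\in U$. If
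$F:\B_r\to\partial\Omega\cap U$ is holomorphic, then $\theta\circ F$ is
pluriharmonic.
\end{lemma}

\begin{proof}
Set $A(x)=2\partial d_{F(x)}(\nu_q)$. As $t\to0^+$,
$t^{-1}d(F(x)+t\tau\nu_q)$ converges to $\re(\tau A(x))$, locally uniformly in
$(x,\tau)\in\B_r\times\C$. By Oka's lemma,
$$\Phi(x,\tau)=-\log\re(\tau A(x))$$
is plurisubharmonic on the set $\{\re(\tau A(x))>0\}$.

Let $D\subset\B_r$ be a closed disc in a complex line, and let
$0<\eta<\frac\pi6$. Choose a holomorphic polynomial $h$ such that
$\vartheta=\theta\circ F+\im h$ satisfies $|\vartheta|<\eta$ on $\partial D$. By
the maximum principle for $\im h$, we have $|\vartheta|<\frac\pi2$ on $D$.
Suppose $m=\max_D\vartheta>\eta$. For $0\le s<\frac\pi2-m$, the function
$$\Phi(x,e^{h(x)+is})=-\log\big(|Ae^h|\cos(\vartheta+s)\big)$$
is subharmonic on $D$. As $s\to\frac\pi2-m$, it stays bounded on $\partial D$
and tends to $+\infty$ at an interior point. This is a contradiction. The same
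argument with $s\le0$ gives $\min_D\vartheta\ge-\eta$. Thus $\theta\circ F$ is a
uniform limit of harmonic functions on $D$.
\end{proof}

\section{Charts near $\partial\Omega$}\label{sec-Charts}

In Sections \ref{sec-Charts}--\ref{sec-Type}, $g$ is an admissible metric on
$\Omega\cap U$ as in Theorem \ref{thm-Type}. After multiplying $g$ by a constant
and renaming $b/a$, we assume
\begin{equation}\label{eq-pinch}
-b\le\Bis_g\le-1.
\end{equation}

Let $r_0=r_0(n,b)\le1$ be the constant in Corollary \ref{cor-flat}. We call
$r\in(0,r_0]$ an \emph{allowed radius} if $p$ has an open neighborhood
$W\subset U'$ such that
$$B_g(z,4r)\subset U'\quad\text{for all }z\in\Omega\cap W.$$
By (A1), every small $r$ is allowed. We will see in Lemma \ref{lem-shrink} that
$r_0$ is allowed.

If $B_g(z,2R)\subset U'$, then $B_g(z,R)$ is relatively compact in
$\Omega\cap U$. Indeed, by (A1), a geodesic from $z$ of length less than $2R$
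converges to a point of $\bar\Omega\cap\overline{U'}$. By (A2), this point lies
in $\Omega$. So $\exp_z$ is defined on the ball of radius $2R$, and the
Hopf-Rinow argument applies.

We fix an allowed radius $r$ and a corresponding $W$. By Corollary
\ref{cor-flat}, for each $z\in\Omega\cap W$ there is a holomorphic map
\begin{equation}\label{eq-chart}
F_z:\B_r\to\Omega\cap U',\qquad F_z(0)=z,\qquad
\tfrac12|e|\le|dF_z(e)|_g\le2|e|,
\end{equation}
where $e$ is any tangent vector. It need not be injective. By lifting curves,
\begin{equation}\label{eq-balls}
B_g(z,s/2)\subset F_z(\B_s)\subset B_g(z,2s)\quad\text{for }0<s\le r.
\end{equation}

\begin{lemma}\label{lem-limit}
If $z_j\in\Omega\cap W$ and $z_j\to q\in\partial\Omega$, then a subsequence of
$F_{z_j}$ converges locally uniformly to a holomorphic map
$F:\B_r\to\partial\Omega\cap U$ with $F(0)=q$.
\end{lemma}

\begin{proof}
Montel's theorem gives a limit $F$ with values in
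$\bar\Omega\cap\overline{U'}$. The function $\psi\circ F\le0$ is
plurisubharmonic and vanishes at $0$. So it vanishes identically.
\end{proof}

\begin{lemma}\label{lem-length}
There is a constant $\kappa=\kappa(n,r)>0$ with the following property. If
$K\subset\Omega\cap W$ is compact, then any curve in $\Omega\cap W$ from a point
of $K$ to a point $z$ has length at least $\kappa\log(1/d(z))-C_K$.
\end{lemma}

\begin{proof}
For $z\in\Omega\cap W$, let $m(z)>0$ be the infimum of $-\psi$ over
$B_g(z,r/16)$. The function $-\psi\circ F_z$ is positive and superharmonic. By
\eqref{eq-balls}, it is at least $m(z)$ on $\B_{r/32}$. By \eqref{eq-Harnack},
it is at least $c_nm(z)$ on $\B_{r/4}$, for some $c_n\in(0,1)$. Since
$F_z(\B_{r/4})\supset B_g(z,r/8)$, we get $m(z')\ge c_nm(z)$ whenever the
distance from $z$ to $z'$ is at most $r/16$. In particular, $\inf_Km>0$. If the
curve has length $l$, then
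$$d(z)^{1/2}\ge m(z)\ge c_n^{1+16l/r}\inf_Km.$$
The lemma follows with $\kappa=r/(32|\log c_n|)$.
\end{proof}

\section{Estimates along the Normal}\label{sec-Normal}

Let $\Gamma$ be a compact neighborhood of $p$ in $\partial\Omega\cap W$. We say
that $\Gamma$ is \emph{disc-free} if no nonconstant holomorphic disc in
$\partial\Omega$ meets $\Gamma$. For $q\in\Gamma$, we write $\nu=\nu_q$, and we
denote by $|v|_\zeta$ the $g$-norm of $v\in\C^n$ at the point $q+\zeta\nu$. Set
$$S(M,t)=\{\zeta\in\C:\ 0<|\zeta|<t,\ |\zeta|\le M\re\zeta\},\qquad L=6/r.$$

The next lemma says that translation into the domain almost decreases the
metric. It is essential that $L$ does not depend on the opening of the sector.

\begin{lemma}\label{lem-translate}
For any $M>1$, there is $t_M>0$ with the following property. For any
$q\in\Gamma$ and $\zeta\in S(M,t_M)$, there is a complex linear form $\lambda$
on $\C^n$ such that $|\zeta\lambda(\nu)|\le\frac12$ and
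\begin{equation}\label{eq-translate}
|v+\tau\lambda(v)\nu|_{\zeta+\tau}\le L|v|_\zeta
\quad\text{for all }v\in\C^n,\ \tau\in S(M,t_M).
\end{equation}
If $\Gamma$ is disc-free, we can take $\lambda=0$.
\end{lemma}

\begin{proof}
Suppose that the assertion fails for $t_M=1/j$ at some $q_j\in\Gamma$ and
$\zeta_j\in S(M,1/j)$, for each $j$. Set $\nu_j=\nu_{q_j}$ and
$z_j=q_j+\zeta_j\nu_j$. For large $j$, we have $z_j\in\Omega\cap W$ and
$d(z_j)\ge|\zeta_j|/(2M)$. By Lemma \ref{lem-limit}, we may assume that
$q_j\to q$ and that $F_j=F_{z_j}$ converges to a map
$F:\B_r\to\partial\Omega\cap U$. By Lemma \ref{lem-phase}, there is a
holomorphic function $h$ on $\B_r$ with $h(0)=0$ and $\im h=-\theta\circ F$.
Thus
\begin{equation}\label{eq-positive}
e^{h(x)}\partial d_{F(x)}(\nu_q)>0.
\end{equation}
If $\Gamma$ is disc-free, then $F$ is constant and $h=0$.

For $\tau\in S(M,1/j)$ and $x\in\B_{r/2}$, set
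$$G(x)=F_j(x)+\tau e^{h(x)}\nu_j.$$
At a point $y$ of the segment from $F_j(x)$ to $G(x)$, the derivative of $d$
along the segment is $2\re\big(\tau e^{h(x)}\partial d_y(\nu_j)\big)$. The
factor $e^{h(x)}\partial d_y(\nu_j)$ converges uniformly to the expression in
\eqref{eq-positive}, and $\re\tau\ge|\tau|/M$. So for large $j$, independently
of $\tau$ and $x$, this derivative is positive. Hence
$G(\B_{r/2})\subset\Omega\cap U$.

Given $v$, set $e=(dF_j(0))^{-1}v$ and $\lambda_j(v)=dh(0)e$. Then
$G(0)=z_j+\tau\nu_j$ and $dG(0)e=v+\tau\lambda_j(v)\nu_j$. By
\eqref{eq-Ahlfors} and \eqref{eq-chart},
$$|dG(0)e|_g\le\frac{2\sqrt2}{r}|e|\le L|v|_{g(z_j)}.$$
This is \eqref{eq-translate}. Since $\theta$ is $C^1$ and $h$ is holomorphic,
$$|\lambda_j(v)|\le C|dF(0)e|\le C|v|+o(1)|e|.$$
For $v=\nu_j$, \eqref{eq-upper} gives $|e|\le CM/|\zeta_j|$. Therefore
$\zeta_j\lambda_j(\nu_j)\to0$. So $\lambda_j$ has the required properties for
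large $j$, a contradiction.
\end{proof}

We take $t_M<1$ so small that $q+\zeta\nu\in\Omega\cap W$ for
$\zeta\in S(M,2t_M)$, and that $d(q+s\nu)=s$ for $0<s<2t_M$, for all
$q\in\Gamma$. Set $E(s)=|\nu|_s^2$. By \eqref{eq-upper},
\begin{equation}\label{eq-E-upper}
E(s)\le2/s^2.
\end{equation}
Taking $v=\nu$ and $\tau=\bar\zeta$ in \eqref{eq-translate}, we get
\begin{equation}\label{eq-E-lower}
4L^2|\nu|_\zeta^2\ge E(2\re\zeta)\quad\text{for }\zeta\in S(M,t_M).
\end{equation}

In the next two lemmas, $N$ denotes either of the following functions:
\begin{align}
N(s)&=\min_{\mu\in\C}|v+\mu\nu|_s,&&\text{where }v\notin\C\nu;
\label{eq-N1}\\
N(s)&=|v|_s,&&\text{where $v\ne0$ and $\Gamma$ is disc-free}.
\label{eq-N2}
\end{align}

\begin{lemma}\label{lem-step}
Let $\Lambda\ge3$, $M=5\Lambda$, and $0<t<t_M/M$. Then
$$\log N(t)\ge\log N(\Lambda t)
+\frac1{16L^2}\int_{2t}^{2\Lambda t}sE(s)\,ds-\log L-1.$$
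\end{lemma}

\begin{proof}
In the case \eqref{eq-N1}, we add a multiple of $\nu$ to $v$, so that
$N(t)=|v|_t$ in both cases. Let $\lambda$ be the form given by Lemma
\ref{lem-translate} at $\zeta=t$, with $\lambda=0$ in the case \eqref{eq-N2}.
Consider the half-disc
$$D=\{\zeta:\ \re\zeta\ge2t,\ |\zeta-2t|\le4\Lambda t\}.$$
For $\zeta\in D$, both $\zeta$ and $\zeta-t$ lie in $S(M,t_M)$. Set
$$u(\zeta)=\log|v+(\zeta-t)\lambda(v)\nu|_\zeta^2-2\log(LN(t)).$$
The vector in this formula is holomorphic in $\zeta$ and does not vanish. By
\eqref{eq-translate}, \eqref{eq-subh} and \eqref{eq-E-lower},
$$u\le0,\qquad
\Delta u\ge4|\nu|_\zeta^2\ge L^{-2}E(2\re\zeta)\quad\text{in }D.$$
For $x\ge2t$, set
$$\chi(x)=L^{-2}\int_{2t}^{\Lambda t}\big(\min(x,s)-2t\big)E(2s)\,ds,
\qquad I=\chi(\Lambda t).$$
Then $\chi$ is $C^{1,1}$, $\chi(2t)=0$, $0\le\chi\le I$, and
$\chi''(x)\ge-L^{-2}E(2x)$. So $u(\zeta)+\chi(\re\zeta)$ is subharmonic in $D$.
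It is at most $0$ on the straight part of $\partial D$, and at most $I$ on the
circular part.

Put $\omega=(\zeta-2t)/(4\Lambda t)$. The harmonic function
$\re(2\omega-\omega^2)$ is at least $0$ on the straight part, at least $1$ on
the circular part, and at most $\frac12$ at $\zeta=\Lambda t$. The maximum
principle gives $u(\Lambda t)+I\le I/2$. Therefore,
$$\log N(\Lambda t)\le\log N(t)+\log L-I/4.$$
Finally, by \eqref{eq-E-upper},
$$\int_t^{\Lambda t}sE(2s)\,ds-L^2I
=\int_t^{2t}sE(2s)\,ds+2t\int_{2t}^{\Lambda t}E(2s)\,ds
\le\frac{\log2+1}2<1.$$
The lemma follows by a change of variables, since $L\ge1$.
\end{proof}

We have no pointwise lower bound for $E$. The integral bound in Lemma
\ref{lem-length} is enough.

\begin{lemma}\label{lem-growth}
Set $\delta=\kappa^2/(32L^2)$. There are $c,t_*>0$ such that, for all
$q\in\Gamma$ and $0<t<t_*$,
$$N(t)\ge c\,t^{-\delta}\min_{\mu\in\C}|v+\mu\nu|
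\quad\text{in the case \eqref{eq-N1}},$$
and $N(t)\ge c\,t^{-\delta}|v|$ in the case \eqref{eq-N2}.
\end{lemma}

\begin{proof}
Choose $\Lambda\ge3$ with $\log L+1\le\delta\log\Lambda$. Set $M=5\Lambda$ and
$t_*=t_M/M$. Given $t<t_*$, choose $k$ such that
$T=\Lambda^kt\in[t_*,\Lambda t_*)$. Then $T<1$, and so
$k\log\Lambda\le\log(1/t)$. Applying Lemma \ref{lem-step} at
$t,\Lambda t,\dots,\Lambda^{k-1}t$, we get
$$\log N(t)\ge\log N(T)+\frac1{16L^2}\int_{2t}^{2T}sE(s)\,ds
-\delta\log\frac1t.$$
The points $q+2T\nu$ lie in a fixed compact subset of $\Omega\cap W$. By the
inequality $sE\ge2\kappa\sqrt E-\kappa^2/s$ and Lemma \ref{lem-length},
$$\int_{2t}^{2T}sE(s)\,ds
\ge2\kappa\int_{2t}^{2T}|\nu|_s\,ds-\kappa^2\log\frac1t
\ge\kappa^2\log\frac1t-C.$$
Hence $N(t)\ge c\,t^{-\delta}N(T)$. We bound $N(T)$ from below by (A1).
\end{proof}

\section{Proof of Theorem \ref{thm-Type}}\label{sec-Type}

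We use Lemma \ref{lem-growth} twice. The first use excludes discs in the
boundary.

\begin{lemma}\label{lem-shrink}
Under the assumptions of Theorem \ref{thm-Type}, some neighborhood of $p$ in
$\partial\Omega$ is disc-free. Moreover, for any $R>0$,
\begin{equation}\label{eq-shrink}
\sup\{|z'-p|:\ z'\in B_g(z,R)\}\to0\quad\text{as }z\to p.
\end{equation}
In particular, $B_g(z,R)$ is relatively compact in $\Omega\cap U$ for $z$ near
$p$.
\end{lemma}

\begin{proof}
Fix any allowed radius $r$, and corresponding $W$ and $\Gamma$. Suppose that a
nonconstant holomorphic disc in $\partial\Omega$ meets the interior of $\Gamma$.
Restricting it to a small disc about a regular point, we get a holomorphic map
$f:\D\to\Gamma$ with $v=f'(0)\ne0$. Let $q=f(0)$. Since $\partial d_q(v)=0$, we
have $v\notin\C\nu_q$. By \eqref{eq-U}, $f+t\nu_q$ maps $\D$ into
$\Omega\cap U$ for small $t>0$. So $|v|_t\le\sqrt2$, by \eqref{eq-Ahlfors}. This
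contradicts Lemma \ref{lem-growth} in the case \eqref{eq-N1}.

Now let $z_j\to p$. By Lemma \ref{lem-limit} and the above, $F_{z_j}$ converges
to the constant $p$, uniformly on $\B_{r/2}$. By \eqref{eq-balls},
\eqref{eq-shrink} holds for $R=r/4$. If it holds for $R$, then it holds for
$2R$, since any point of $B_g(z,2R)$ lies in $B_g(z',R)$ for some
$z'\in B_g(z,R)$. So it holds for all $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Type}]
By Lemma \ref{lem-shrink}, the radius $r=r_0(n,b)$ is allowed, and we can choose
$\Gamma$ to be disc-free. Then $\kappa$, $L$ and $\delta$ depend only on $n$ and
the constant $b$ in \eqref{eq-pinch}. Any $z\in\Omega$ near $p$ has the form
$q+d(z)\nu_q$ with $q\in\Gamma$. So Lemma \ref{lem-growth}, in the case
\eqref{eq-N2}, gives \eqref{eq-growth}.

Assume that $\partial\Omega$ is smooth near $p$. Let $f:(\C,0)\to(\C^n,p)$ be a
nonconstant holomorphic germ, let $m$ be the order of vanishing of $f-p$, and
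suppose $|d(f(\zeta))|\le C|\zeta|^k$ for some $k\ge1$. The D'Angelo type
\cite{DA} is the supremum of all such quotients $k/m$. For small $s>0$, set
$$f_s(\zeta)=f(s\zeta)+4Cs^k\nu_p.$$
By \eqref{eq-U}, $f_s(\D)\subset\Omega\cap U$ and $d\circ f_s\le7Cs^k$.
Moreover, $|f_s'(\frac12)|\ge cs^m$. By \eqref{eq-Ahlfors} and
\eqref{eq-growth},
$$2\sqrt2\ge|f_s'(\tfrac12)|_g\ge c's^{m-k\delta}.$$
Letting $s\to0$, we get $k/m\le1/\delta$.
\end{proof}

\section{Vector Fields on the Ball}\label{sec-Ball}

The exponent $n+1$ enters the proof of Theorem \ref{thm-Main} through the
following lemma. The vector field may have zeros. Its norm is
$\|\xi\|=\sup_\B|\xi|$, measured in the Euclidean metric.

\begin{lemma}\label{lem-ball}
Let $\xi:\B\to\C^n$ be holomorphic. Assume that the trajectories of $\xi$,
$i\xi$ and $-i\xi$ exist in $\B$ for all positive times. Let $T_s$ be the flow
of $\xi$, and set
$$J(s)=\frac{|\det dT_s(0)|^2}{(1-|T_s(0)|^2)^{n+1}}.$$
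Then
$$J(s)\le\Big(1+\frac{s\|\xi\|}{(n+1)^2}\Big)^{-n-1}\quad\text{for }s\ge0.$$
\end{lemma}

\begin{proof}
The field $i\xi$ generates a one-parameter group of automorphisms of $\B$. Such
generators have the form $a-\langle x,a\rangle x-iAx$, with $a\in\C^n$ and $A$
Hermitian. Hence, with $b=-ia$,
\begin{equation}\label{eq-xi}
\xi(x)=b+\langle x,b\rangle x-Ax.
\end{equation}
Since the forward trajectories of $\xi$ stay in $\B$,
$$\re\langle\xi(x),x\rangle=2\re\langle x,b\rangle-\langle Ax,x\rangle\le0
\quad\text{for }|x|=1.$$
Using $x$ and $-x$, we see that $A\ge0$ and $2|b|\le\|A\|$. So
$\|\xi\|\le2\tr A$. Set $Q=J^{-1/(n+1)}$. Since $J'(0)=-2\tr A$, we get
$Q'(0)\ge\|\xi\|/(n+1)$. It remains to prove
\begin{equation}\label{eq-Q}
Q(s)\ge1+\frac{s\,Q'(0)}{n+1}.
\end{equation}

Both sides depend continuously on $(b,A)$. Replacing $A$ by $A+\eta I$ with
$\eta>0$, we may assume that $\xi$ points strictly inward on $\partial\B$. Then
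$\xi$ has a zero in $\B$. We move this zero to the origin by an automorphism.
The new field again has the form \eqref{eq-xi}, now with $b=0$. After a unitary
transformation, it is $-(\lambda_1x^1,\dots,\lambda_nx^n)$ with $\lambda_k\ge0$.
Let $y$ be the image of the old origin. The number $J(s)$ is the Jacobian of
$T_s$ with respect to the invariant volume form of $g_0$. So we can compute it
at $y$ in the new coordinates:
$$J(s)=e^{-2s\sum\lambda_k}
\Big(\frac{1-|y|^2}{1-\sum e^{-2\lambda_ks}|y^k|^2}\Big)^{n+1}.$$
With $\mu=\frac2{n+1}\sum\lambda_k$ and $a_k=|y^k|^2/(1-|y|^2)$, this gives
$$Q(s)=e^{\mu s}\Big(1+\sum_ka_k(1-e^{-2\lambda_ks})\Big),\qquad
Q'(0)=\mu+\sum_k2a_k\lambda_k.$$
Put $\sigma_k=2\lambda_ks/(n+1)$. Then $\sigma_k\le\mu s$ and
$\sigma_k\le2\lambda_ks$, and hence
$$e^{\mu s}(1-e^{-2\lambda_ks})\ge e^{\sigma_k}(1-e^{-\sigma_k})\ge\sigma_k.$$
Therefore $Q(s)\ge1+\mu s+\sum a_k\sigma_k$, which implies \eqref{eq-Q}.
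\end{proof}

\section{Proof of Theorem \ref{thm-Main}}\label{sec-Main}

We write $V=\det(g_{i\bar j})$ and $\nu=\nu_p$. For the Cheng-Yau metric,
$V=e^{(n+1)w}$.

\begin{lemma}\label{lem-decay}
Let $0<\beta<n+1$. There are constants $\Lambda>1$ and $\epsilon\in(0,1)$,
depending only on $n$ and $\beta$, with the following property. Let $\Omega$ be
a bounded pseudoconvex domain with $C^2$ boundary near $p$, and let $g$ be an
admissible metric on $\Omega\cap U$ with $|H_g+2|\le\epsilon$. Then, for any
sufficiently small $t>0$, there is $t'\in(t,\Lambda t]$ such that
\begin{equation}\label{eq-decay}
V(p+t'\nu)\le\Lambda^{-\beta}V(p+t\nu).
\end{equation}
\end{lemma}

\begin{proof}
Since $\beta<n+1$, we can fix $\Lambda$ so large that
\begin{equation}\label{eq-Lambda}
\Big(1+\frac{\Lambda-1}{8(n+1)^2}\Big)^{n+1}>\Lambda^\beta.
\end{equation}
Suppose that no $\epsilon$ works. Then there are $\Omega_j$, $p_j$, $U_j$ and
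$g_j$ with $|H_{g_j}+2|\le1/j$, for each of which the conclusion fails at
arbitrarily small values of $t$. By rigid motions, we assume that $p_j=0$ and
that the normals all equal $\nu$. We choose $U_j$ and $U_j'$ as in Section
\ref{sec-Prelim}, and we write $d_j$, $\psi_j$ and $V_j$ for the corresponding
functions.

{\it Step 1. Charts.} For large $j$, we have $-3\le\Bis_{g_j}\le-\frac12$, so
Lemma \ref{lem-shrink} applies to $g_j$. We can therefore choose a value $t_j$
at which the conclusion fails, so small that the following holds for
$z_j=t_j\nu$. The ball $B_j=B_{g_j}(z_j,j)$ is relatively compact in
$\Omega_j\cap U_j'$, and
\begin{equation}\label{eq-flat}
|2\partial d_j(\nu)-1|\le1/j\quad\text{in }B_j.
\end{equation}
By Lemma \ref{lem-charts} and a diagonal argument, there are $r_j\to1$ and
locally biholomorphic maps
$$F_j:\B_{r_j}\to B_j,\qquad F_j(0)=z_j,$$
such that $F_j^*g_j\to g_0$ locally uniformly in $\B$.

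{\it Step 2. The limit vector field.} Set
$$\ell_j=\min_{|x|\le1/4}d_j(F_j(x))\in(0,t_j],\qquad
\xi_j(x)=\ell_j\,(dF_j(x))^{-1}\nu.$$
The field $\xi_j$ is holomorphic, and $F_j$ maps its trajectories to straight
lines with velocity $\ell_j\nu$. We apply \eqref{eq-Harnack} to
$-\psi_j\circ F_j$. By Lemma \ref{lem-DF}, for any compact $K\subset\B$ there is
$c_K>0$ such that
\begin{equation}\label{eq-depth}
d_j\circ F_j\ge c_K\ell_j\quad\text{on $K$, for large $j$}.
\end{equation}
By \eqref{eq-upper},
\begin{equation}\label{eq-speed}
|\xi_j|_{F_j^*g_j}\le\frac{\sqrt2\,\ell_j}{d_j\circ F_j}.
\end{equation}
So the $\xi_j$ are locally uniformly bounded. After passing to a subsequence,
they converge locally uniformly to a holomorphic field $\xi$ on $\B$.

We claim that $\|\xi\|\ge\frac18$. Consider the trajectory of $-\xi_j$ starting
at a point where the minimum $\ell_j$ is attained. By \eqref{eq-flat},
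$d_j\circ F_j$ decreases along it at a rate of at least $\ell_j/2$. Since
$d_j\circ F_j>0$, the trajectory must leave $\B_{1/2}$ by time $2$. Hence
$\sup_{\B_{1/2}}|\xi_j|\ge\frac18$, and the claim follows.

{\it Step 3. The flow exists in a half-plane.} Fix $x\in\B$ and
$|\vartheta|<\frac\pi2$. Let $y:[0,s_0]\to\B$ be a trajectory of
$e^{i\vartheta}\xi$ with $y(0)=x$. The trajectories $y_j$ of
$e^{i\vartheta}\xi_j$ from $x$ converge to $y$ uniformly on $[0,s_0]$. By
\eqref{eq-flat}, $d_j\circ F_j$ increases along $y_j$ once $1/j<\cos\vartheta$.
So \eqref{eq-speed} and \eqref{eq-depth}, with $K=\{x\}$, give in the limit
\begin{equation}\label{eq-bounded-speed}
|\xi(y(s))|_{g_0}\le\sqrt2/c_{\{x\}}\quad\text{for }0\le s\le s_0.
\end{equation}
The bound is independent of $\vartheta$ and $s_0$. By continuous dependence on
$\vartheta$, it also holds for $\vartheta=\pm\frac\pi2$. Since $g_0$ is
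complete, the trajectories of $\xi$ and $\pm i\xi$ exist for all positive times.
Thus Lemma \ref{lem-ball} applies to $\xi$.

{\it Step 4. Comparison of volumes.} Let $s=\Lambda-1$. Near $0$, the time $s$
maps $T^j_s$ of $\xi_j$ are defined for large $j$ and converge uniformly to
$T_s$. They satisfy $F_j\circ T^j_s=F_j+s\ell_j\nu$, and so
$$\det dF_j(T^j_s(0))\,\det dT^j_s(0)=\det dF_j(0).$$
Since $\det(F_j^*g_j)=(V_j\circ F_j)|\det dF_j|^2$, we obtain
$$\frac{V_j(z_j+s\ell_j\nu)}{V_j(z_j)}
=\frac{\det(F_j^*g_j)(T^j_s(0))}{\det(F_j^*g_j)(0)}\,|\det dT^j_s(0)|^2
\to J(s).$$
By Lemma \ref{lem-ball} and \eqref{eq-Lambda}, $J(s)<\Lambda^{-\beta}$.
Moreover, $t_j'=t_j+s\ell_j$ lies in $(t_j,\Lambda t_j]$. So \eqref{eq-decay}
holds at $t_j$ for large $j$. This contradicts the choice of $t_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Main}]
Fix $\beta$ with
$$n+\frac2{2+\alpha}<\beta<n+1,$$
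and take $\Lambda$ and $\epsilon$ from Lemma \ref{lem-decay}.

We first derive a lower bound for $V$. Choose $t_*>0$ such that Lemma
\ref{lem-decay} applies for $t<t_*$, and that $p+t\nu\in\Omega\cap U$ for
$0<t\le\Lambda t_*$. Starting from $t_0=t<t_*$, we define $t_{k+1}=t_k'$ as long
as $t_k<t_*$. Then
$$t_k\le\Lambda^kt,\qquad V(p+t_k\nu)\le\Lambda^{-k\beta}V(p+t\nu).$$
By (A1), $V\ge c>0$. So the process stops at some $k$ with $t_k\ge t_*$.
Therefore,
\begin{equation}\label{eq-V-lower}
V(p+t\nu)\ge c\Lambda^{k\beta}\ge c\,(t_*/t)^\beta.
\end{equation}

Next, suppose that $\partial\Omega$ is not strictly pseudoconvex at $p$. We
choose unitary coordinates with basis $e_1,\dots,e_n$ such that $p=0$,
$\nu=e_n$, and $e_1$ is a null vector of the Levi form. There is a defining
function
$$\rho(z)=-\re z^n+\re P(z)+\mathcal L(z)+O(|z|^{2+\alpha}),$$
where $P$ is a holomorphic quadratic form and $\mathcal L$ is a Hermitian form
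with $\mathcal L(e_1)=0$. For $k<n$, set
$f_k(\zeta)=\zeta e_k+P(e_k)\zeta^2e_n$. For small $\zeta$ and $t>0$,
$$\rho(f_k(\zeta)+te_n)\le\rho(f_k(\zeta))-\frac t2
\le\mathcal L(e_k)|\zeta|^2+C|\zeta|^{2+\alpha}-\frac t2.$$
So $f_k+te_n$ maps the disc of radius $ct^{1/2}$ into $\Omega\cap U$. For $k=1$,
the same is true with the radius $ct^{1/(2+\alpha)}$. By \eqref{eq-Ahlfors} and
\eqref{eq-upper}, we have at the point $te_n$
$$|e_1|_g^2\le Ct^{-2/(2+\alpha)},\qquad
|e_k|_g^2\le Ct^{-1}\ \ (1<k<n),\qquad |e_n|_g^2\le Ct^{-2}.$$
Hadamard's inequality gives
$$V(p+t\nu)\le\prod_{k=1}^n|e_k|_g^2\le Ct^{-n-2/(2+\alpha)}.$$
For small $t$, this contradicts \eqref{eq-V-lower}.
\end{proof}

\section{The Cheng-Yau Metric and the Squeezing Function}\label{sec-Appl}

\begin{proof}[Proof of Theorem \ref{thm-CY}]
The implication (i)$\Rightarrow$(ii) is the known local result recalled in the
introduction; see \cite{Go}. The implication (ii)$\Rightarrow$(iii) is trivial.
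The Cheng-Yau metric is admissible, so (iii)$\Rightarrow$(i) is Theorem
\ref{thm-Main}, with $\epsilon_n=\epsilon(n,1)$.

For the last assertion, set
$R^0_{i\bar jk\bar l}=-g_{i\bar j}g_{k\bar l}-g_{i\bar l}g_{k\bar j}$. By
\eqref{eq-KE}, the Ricci tensor of $g$ is $-(n+1)g$. Hence
$\langle R,R^0\rangle=|R^0|^2=2n(n+1)$, and
$$|R|^2=2n(n+1)+|R-R^0|^2.$$
So \eqref{eq-ACH} holds if and only if $|R|^2\to2n(n+1)$ as $z\to p$. If
$\Omega$ is strictly pseudoconvex, then $|R|$ therefore extends continuously.
Conversely, assume that $|R|$ extends continuously to $\bar\Omega$. By the
equivalence of (i) and (ii), the set of strictly pseudoconvex points is
$$\{p\in\partial\Omega:\ |R|^2(p)=2n(n+1)\},$$
which is closed. It is also open, and it contains any point of $\partial\Omega$
farthest from the origin. The boundary of a smoothly bounded pseudoconvex domain
in $\C^n$, $n\ge2$, is connected. So this set is all of $\partial\Omega$.
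\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Squeeze}]
Let $g$ be the Bergman metric of $\Omega$ divided by $n+1$, which equals $g_0$
when $\Omega=\B$. Let $\sigma>\frac12$. If $s_\Omega(z)>\sigma$, there is a
biholomorphism $f$ of $\Omega$ onto a domain $\Omega'$ with $f(z)=0$ and
$\B_\sigma\subset\Omega'\subset\B$. On the diagonal, the Bergman kernel of
$\Omega'$ lies between those of $\B$ and $\B_\sigma$. By the Cauchy-Schwarz
inequality and Montel's theorem, it converges near $0$, with all derivatives, to
the kernel of $\B$ as $\sigma\to1$, uniformly in $\Omega'$. So we can choose
$\sigma=\sigma(n,\alpha)$ such that $|H_g+2|\le\epsilon(n,\alpha)$ at every
point $z$ with $s_\Omega(z)>\sigma$. By assumption, this includes all
$z\in\Omega\cap U$, for some neighborhood $U$ of $p$.

It remains to check that $g$ is admissible. The Bergman metric dominates the
Carath\'eodory metric. This gives (A1). It also gives
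$|v|_g\ge(n+1)^{-1/2}|df(v)|$ everywhere in $\Omega$, for $f$ as above. A curve
from $z\in\Omega\cap U$ to $\partial\Omega$ leaves the compact set
$f^{-1}(\bar\B_{1/2})$, and so has length at least $\frac12(n+1)^{-1/2}$. If a
curve converges to a point of $\partial\Omega\cap U$, this applies to each of
its tails. Hence (A2) holds, and Theorem \ref{thm-Main} applies.
\end{proof}

\appendix

\section{Holomorphic Charts}\label{sec-Appendix}

The following lemma is a version of a standard construction; see Tian and Yau
\cite{TY} and Wu and Yau \cite{WY}. We give the proof, since we assume no bounds
on the derivatives of the curvature. Let $(M_*,g_*)$ be either $\C^n$ with the
Euclidean metric or $(\B,g_0)$. Let $H_*\in\{0,-2\}$ be its holomorphic
sectional curvature, and let $B_*(R)$ be its metric ball of radius $R$ about
$0$.

\begin{lemma}\label{lem-charts}
Let $0<R'<R$, and let $(M_j,g_j,z_j)$ be pointed K\"ahler manifolds of dimension
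$n$. Assume that $B_{g_j}(z_j,R)$ is relatively compact, and that
$\sup|H_{g_j}-H_*|\to0$, where the supremum is taken over this ball. Then, for
large $j$, there are holomorphic maps $F_j:B_*(R')\to B_{g_j}(z_j,R)$ such that
$F_j(0)=z_j$ and $F_j^*g_j\to g_*$ uniformly.
\end{lemma}

\begin{proof}
Choose unitary maps $A_j:T_0M_*\to T_{z_j}M_j$, and consider
$\pi_j=\exp_{z_j}\circ A_j\circ\exp_0^{-1}$ on $B=B_*(R)$. In unitary frames,
the curvature tensors of $g_j$ converge uniformly to that of $g_*$. We write the
Jacobi equation in parallel unitary frames along radial geodesics. It shows that
$\pi_j$ is an immersion for large $j$, and that the pulled-back metrics and
complex structures converge uniformly to those of $M_*$. We denote them by $g_j$
and $J_j$.

The distance $\varrho$ from $0$ is the same for $g_j$ and $g_*$. By the Hessian
comparison theorem, $\nabla^2\varrho^2\ge g_j$ for large $j$. So $(B,J_j)$ is
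Stein, and the weight $C\varrho^2$ dominates the Ricci curvature for a fixed
large $C$. Let $x^1,\dots,x^n$ be the standard coordinates on $M_*$. Then
$\bar\partial_{J_j}x^k\to0$ uniformly. By H\"ormander's estimate, in the form
given in \cite{De}, there are functions $u^k_j$ with
$$\bar\partial_{J_j}u^k_j=\bar\partial_{J_j}x^k,\qquad
\|u^k_j\|_{L^2(B)}\le C\|\bar\partial_{J_j}x^k\|_{L^2(B)}\to0.$$
On a K\"ahler manifold, $\|\partial\phi\|_{L^2}=\|\bar\partial\phi\|_{L^2}$ for
functions $\phi$ with compact support. Using cutoff functions, we get
$du^k_j\to0$ in $L^2_{\rm loc}$.

The functions $f^k_j=x^k-u^k_j$ are $J_j$-holomorphic, and hence
$g_j$-harmonic. The metrics $g_j$ on $B$ have bounded curvature and are
uniformly equivalent to $g_*$. So their injectivity radii are bounded below on
compact subsets \cite{CGT}, and they have harmonic coordinates of uniform size
with uniform $C^{1,1/2}$ bounds there \cite{JoK}. The Schauder estimates give
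locally uniform bounds on $f^k_j$, $\nabla f^k_j$ and $\nabla^2f^k_j$. Thus the
functions $f^k_j$ and $\langle df^k_j,df^l_j\rangle_{g_j}$ are locally
equicontinuous. They converge in $L^1_{\rm loc}$, and hence locally uniformly,
to $x^k$ and $\langle dx^k,dx^l\rangle_{g_*}$.

Fix $R''\in(R',R)$, and subtract constants so that $f_j=(f_j^1,\dots,f_j^n)$
vanishes at $0$. For large $j$, the map $f_j:(B_*(R''),J_j)\to M_*$ is locally
biholomorphic, and it distorts lengths by a factor $1+o(1)$. So each radial
geodesic of $B_*(R')$ lifts through $f_j$ to a curve from $0$ of length less
than $R''$. The end points of the lifts define a holomorphic right inverse
$\sigma_j$ of $f_j$ on $B_*(R')$. We take $F_j=\pi_j\circ\sigma_j$.
\end{proof}

\begin{corollary}\label{cor-flat}
There is $r_0=r_0(n,b)\in(0,1]$ with the following property. Let $0<r\le r_0$,
and let $B_g(z,2r)$ be a relatively compact ball in a K\"ahler manifold of
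dimension $n$, on which $|H_g|\le b$. Then there is a holomorphic map
$F:\B_r\to B_g(z,2r)$ such that $F(0)=z$ and
$\frac12|e|\le|dF(e)|_g\le2|e|$ for all tangent vectors $e$.
\end{corollary}

\begin{proof}
Otherwise, there are counterexamples $(g_j,z_j,r_j)$ with $r_j\to0$. The
curvature of $r_j^{-2}g_j$ tends to $0$. Lemma \ref{lem-charts}, with
$M_*=\C^n$, $R'=1$ and $R=2$, gives a contradiction.
\end{proof}

\end{document}
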